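\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\Z}{\mathcal Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title[Equations of $p$-Laplacean type without second derivatives]
{Homogeneous equations of $p$-Laplacean type whose solutions have no second derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the standard growth and ellipticity conditions of
$p$-Laplacean type do not imply the existence of second derivatives,
even for scalar autonomous equations with zero right hand side. For
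$n\geq 6$ and all large $p$ we construct an equation $\dv a(Du)=0$ with
a $C^1$-solution whose gradient is not of bounded variation. In high
dimensions, and for large $p$, every prescribed order of fractional
differentiability can fail. The singularities lie on a Cantor set of
critical points whose dimension is arbitrarily close to $n$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and results}
We study scalar equations of the form
\begin{equation}\label{eq}
\dv a(Du)=0\qquad\text{in }\Omega\subset\R^n ,
\end{equation}
where $a\in C^1(\R^n,\R^n)$ vanishes at the origin and satisfies
\begin{equation}\label{asp}
|\partial a(\xi)|\leq L|\xi|^{p-2},\qquad
\nu|\xi|^{p-2}|\zeta|^2\leq\langle\partial a(\xi)\zeta,\zeta\rangle
\end{equation}
for all $\xi,\zeta\in\R^n$, with $p>2$ and $0<\nu\leq L$. The model is
the $p$-Laplace equation. Weak solutions have H\"older continuous
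gradient \cite{DiB,To}, and the non-linear expression $|Du|^{(p-2)/2}Du$
belongs to $W^{1,2}_{\rm loc}$, a fact going back to \cite{Uh}. For $Du$
itself this gives only fractional derivatives, of any order below $2/p$.

Fractional spaces are also the setting of the Calder\'on-Zygmund theory
of Mingione \cite{Min}, who proved that
\begin{equation}\label{ming}
-\dv a(Du)=\mu\quad\Longrightarrow\quad
Du\in W^{\frac{1-\ep}{p-1},p-1}_{\rm loc}
\end{equation}
for solutions obtained by approximation, $\mu$ being a measure. In
discussing the exponent $1/(p-1)$, he points out that the existence of
second derivatives is unclear even when $\mu=0$. The theory has since
been brought to its final form for the flux $a(Du)$
\cite{AKM,CM,DKM1,DKM2}, and the $C^{p'}$-conjecture has recently been
proved \cite{Cp1,Cp2}. These results do not give second derivatives of
$u$.

With a non-zero right hand side, one-dimensional examples show that
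differentiability is lost; see for instance \cite{BrS}. Such examples
say nothing about \eqref{eq}, where the known results are all positive:
$p$-harmonic functions belong to $W^{2,2}_{\rm loc}$ when $n=2$
\cite{IM}, and when $p<3+2/(n-2)$ \cite{MW,DPZZ}; see \cite{Kim} for a
recent refinement of the underlying estimates. The problem for general
$p>2$ is recorded as open in \cite{CM}.

\subsection{Second derivatives}
For the class \eqref{asp} the answer is negative.

\begin{theorem}[No second derivatives]\label{main1}
There exists $p_0$ such that, for every $p\geq p_0$ and every $n\geq6$,
there are a vector field $a$ satisfying \eqref{asp} and a weak solution
$u\in C^1(B_1)$ to \eqref{eq} such that $Du\notin BV(B_{1/2},\R^n)$. In
particular $u\notin W^{2,1}_{\rm loc}(B_1)$.
\end{theorem}

The number $p_0$ does not depend on $n$, so the examples occur in the
range $p\leq n$ of measure data problems as well.

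\subsection{Fractional derivatives and critical sets}
Theorem \ref{main1} follows from a more precise statement.

\begin{theorem}[Loss of fractional differentiability]\label{main2}
Let $n\geq6$ be even, $2/(n-2)<\gamma<1$ and $d<n$. For every
$p\geq p_0(n,\gamma,d)$ there are a vector field $a$, smooth outside the
origin and satisfying \eqref{asp}, a weak solution $u\in C^1(B_1)$ to
\eqref{eq}, and a non-empty compact set $\Sigma\subset B_{1/2}$ with
$\dim_{\mathcal H}\Sigma>d$, such that $Du=0$ on $\Sigma$ and
\[
Du\notin W^{\gamma,1}(B,\R^n)\qquad
\text{for every ball $B\subset B_1$ centered on $\Sigma$.}
\]
\end{theorem}

Hence there is no positive order of differentiability of $Du$ that is
valid for all $n$ and $p$. {\em The degeneration of the exponent in
\eqref{ming} as $p\to\infty$ persists when the datum is removed.}

We do not settle the problem for the $p$-Laplace equation itself. Our
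vector fields are not gradients, and $p_0$ comes from a compactness
argument. See Section \ref{open}.

\subsection{The construction}
The field $a$ is an infinite nest of affine copies of one block. The
block forces every solution close to a fixed quadratic saddle $Q$ to
contain about $k^{n-2}$ affine copies of $Q$. These have height about
$1/k$, width about $1/k$ in $n-2$ directions, and width about $1$ in the
other two. Since the equation is autonomous, all copies meet the same
next block, and their errors cannot be corrected separately. The block
must therefore work {\em with a tolerance independent of $k$}.

To achieve this we first reduce the equation to a family of planar
Dirichlet problems depending on $n-2$ parameters. The planar operator is
a perturbation of $u_{tt}+\partial_r\operatorname{sign}u_r$. Its facets
merge into rectangles on which $u$ is exactly affine, and these
rectangles survive perturbations of the data. A ripple of period about
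$1/k$ in the operator reads their slopes, and makes the solution
oscillate in the parameters.

Facets and their merging are familiar from singular diffusion equations
\cite{KG}. We also use the link between gradient constraints and
obstacles found by Brezis \& Sibony \cite{BS}, and Savin's small
perturbation theorem \cite{Sa}. Designing an equation around a
prescribed solution is a classical device; see for instance
\cite{SY,Mo}.

Section 2 contains preliminary material. Section 3 shows how to recover
an accurate copy of $Q$ from a rough one. Section 4 gives the reduction
to planar problems, which are studied in Section 5. The block is
assembled in Section 6, and the theorems are proved in Section 7.

\section{Preliminaries, monotone graphs}
\subsection{Notation}
Unless otherwise stated $n\geq6$ is even, and $j:=n-2$. Points are
written $z=(x,y)$ with $x\in\R^j$ and $y=(t,r)\in\R^2$. Accordingly
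$\xi=(\xi_x,\xi_y)$, with $\xi_x=(\xi_1,\dots,\xi_j)$ and
$\xi_y=(\xi_t,\xi_r)$. We set $Q_M(z):=\langle Mz,z\rangle/2$ and
\[
Q(z):=x_1t+x_2r+x_3x_4+\dots+x_{j-1}x_j=Q_{M_0}(z),
\]
so that $M_0^2=I$ and $\operatorname{tr}M_0=0$. For $3\leq i\leq j$,
$x_{i'}$ is the variable multiplying $x_i$ in $Q$. We write
$[s]_\kappa:=\operatorname{sign}(s)(|s|-\kappa)_+$. The letters $c,C$
denote positive constants that may change from line to line.

If $u$ solves \eqref{eq}, then
\begin{equation}\label{aff}
c^{-1}\big(u(z_0+Tz)-\langle\xi_0,Tz\rangle\big)\quad
\text{is a solution for}\quad
\zeta\mapsto T^{-1}a(\xi_0+cT^{-\top}\zeta).
\end{equation}
In particular the dilations $u(\ell z)/\ell$ preserve the equation.

\subsection{Fields and graphs}
A field is {\em regular} if it is smooth, with bounded and uniformly
positive definite derivative. Solutions for regular fields are smooth,
and their derivatives satisfy the maximum principle \cite{Gi}. We denote
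by $\A$ the class of regular fields equal to the identity outside $B_1$.
For $a\in\A$ we have $|a(\xi)-\xi|\leq2$, and $(|Du|-1)_+$ is
subharmonic for every solution $u$.

A {\em graph} is a maximal monotone multivalued map $\B$ defined on the
whole space. It is locally bounded, and the sets $\B^{-1}(X)$ are closed
and convex. A solution for $\B$ is a Lipschitz function $u$ together
with a divergence free flux $X\in\B(Du)$. For two points $(\xi,X)$,
$(\xi',X')$ of a graph we write
\[
\E:=\langle X-X',\xi-\xi'\rangle\geq0 .
\]
A function $F$ on the graph is {\em controlled} if $|F-F'|^2\leq C\E$.
The graph is {\em cocoercive} if $X$ is controlled, and {\em
paramonotone} if $\E=0$ implies $X'\in\B(\xi)$. These properties can be
checked locally in $\xi$, by dividing the segment $[\xi,\xi']$ into
short equal pieces. Gradients of smooth convex functions are cocoercive
on bounded sets.

Let $\B$ be paramonotone and let $\hat X\in\B(\hat\xi)$ be bounded
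functions on a bounded set $G$. Suppose that $(\xi_l,X_l)$ are bounded
and approach the graph uniformly, and that $\xi_l\rightharpoonup\xi$.
Then
\begin{equation}\label{para}
\limsup_l\int_G\langle X_l-\hat X,\xi_l-\hat\xi\rangle\leq0
\quad\Longrightarrow\quad\hat X\in\B(\xi)\ \text{ a.e.\ in }G .
\end{equation}
Indeed, along a subsequence $\xi_l$ approaches the convex set
$\B^{-1}(\hat X)$ almost everywhere, and Mazur's lemma applies.

\begin{lemma}[Small perturbations]\label{savin}
Let $U$ be harmonic in $\Omega$, let $O$ be open, and let
$K\subset\Omega$ be compact with $DU(K)\subset O$. For every $\ep>0$
there is $\eta>0$ with the following property. If $u$ is a solution in
$\Omega$ for a graph that is a positive multiple of the identity on $O$,
and $|u-U|\leq\eta$, then $u$ is harmonic near $K$ and $|Du-DU|\leq\ep$
on $K$.
\end{lemma}
\begin{proof}
By monotonicity, $u$ is harmonic in the viscosity sense with respect to
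test functions whose gradient at the contact point lies in $O$. So
$v=u-U$ is a viscosity solution of $\chi(Dv+DU)\triangle v=0$, where
$0\leq\chi\in C_c^\infty(O)$ equals $1$ near $DU(K)$. Savin's theorem
\cite[Theorem 1.1]{Sa} states that, if a degenerate elliptic equation is
smooth and uniformly elliptic near the zero solution, then sufficiently
small viscosity solutions are as small as we wish in $C^2$ in the
interior.
\end{proof}

\subsection{Two ways of producing fields}
\begin{lemma}[A field vanishing near the origin]\label{cut}
Split the coordinates into two groups $I,J$. There is a smooth
cocoercive field $S$, vanishing near $0$ and equal to the identity
outside $B_1$, of the form $S=(D_IG,-D_JG)$. Any field of this form
satisfies
\begin{equation}\label{exact}
\partial S(\xi):M=0
\end{equation}
for all $\xi$ and all symmetric $M$ with vanishing $II$ and $JJ$ blocks.
\end{lemma}
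\begin{proof}
Choose a radial $\omega\in C_c^\infty(B_1)$ such that
$|\cdot|^2/2+\omega$ is convex and vanishes near $0$. Let $\theta$ be
smooth, with $0\leq\theta\leq1$, $\theta=0$ on $B_1$ and $\theta=1$
outside $B_2$. Put
\[
G:=\tfrac12(|\xi_I|^2-|\xi_J|^2)
+\omega(\xi_I)\big(1-\theta^2(\xi_J/\Lambda)\big)
-\omega(\xi_J)\big(1-\theta^2(\xi_I/\Lambda)\big).
\]
The symmetric part of $\partial S$ is $G_{II}\oplus(-G_{JJ})$, whence
\eqref{exact}. For $|\xi_I|,|\xi_J|\leq\Lambda$ the field is the
gradient of a convex function. For $|\xi_I|\leq1$ and
$|\xi_J|\geq\Lambda$ we have $G_{II}\geq\theta^2$, $-G_{JJ}\geq1/2$ and
$|G_{IJ}|\leq C\theta$, if $\Lambda$ is large. The same holds with $I,J$
exchanged, and elsewhere $S$ is the identity. Thus
$|\partial S\,\zeta|^2\leq C\langle\partial S\,\zeta,\zeta\rangle$. It
remains to rescale.
\end{proof}

The letter $S$ will be reserved for the planar field, which satisfies
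\eqref{exact} for the Hessian of $q(y):=y_1y_2$. We fix $\varrho>0$ with
$S=0$ on $\overline B_{4\varrho}$.

The second device is a {\em correction}. Let $DU$ be a diffeomorphism on
an annulus, and let $\partial a$ be positive definite on its image.
Suppose that $f=\dv a(DU)$ has zero mean and is supported in a fixed
compact subset of the annulus. Bogovski\u\i's linear operator \cite{Bo}
gives a smooth $Y$, compactly supported in the annulus, with $\dv Y=f$
and $\|Y\|_{C^1}\leq C\|f\|_{C^1}$. If $f$ is small, then
$a-Y\circ(DU)^{-1}$ is still elliptic there and has $U$ as an exact
solution.

\subsection{Gradient constraints}
Let $\Omega$ be bounded, open and convex, let $P$ be a convex body with
support function $h_P$, and let $Du\in P$ in $\Omega$. Denote by
$u^-\leq u^+$ the smallest and the largest function with gradient in $P$
and the boundary values of $u$. We say that $u$ solves the {\em obstacle
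problem for} $(\B,P)$ if there is $X\in\B(Du)$ such that
\begin{equation}\label{vi}
\int_\Omega\langle X,D\varphi\rangle\leq0\qquad
\text{for all Lipschitz $\varphi$ with }u^-\leq u-\varphi\leq u^+ .
\end{equation}
If $Dw\in P$ and $|u-w|\leq\kappa$ on $\partial\Omega$, then
$u^--\kappa\leq w\leq u^++\kappa$. In that case every Lipschitz
$\varphi$ lying pointwise between $0$ and $[u-w]_\kappa$ is admissible
in \eqref{vi}.

\begin{lemma}\label{hier}
Let $\B$ be paramonotone. Let $u_l\to u$ uniformly in $\Omega$, with
bounded gradients, and let $\dv(Y_l+X_l)=0$. Assume that $(Du_l,X_l)$
approaches $\B$ uniformly, and that $\langle Y_l,Du_l-\xi\rangle\geq0$
for all $\xi\in P$. If $Du\in P$, then $u$ solves the obstacle problem
for $(\B,P)$.
\end{lemma}
\begin{proof}
For a Lipschitz, strongly monotone field, the problem with obstacles
$u^\pm$ has a unique solution $\hat u$, and the comparison principle
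holds \cite{KS}. Comparing $\hat u(\cdot+h)-h_P(h)$ with $\hat u$ on
$\Omega\cap(\Omega-h)$ gives $D\hat u\in P$; this is the argument of
\cite{BS}. Approximating $\B$ by such fields and using Minty's lemma, we
obtain a solution $(\hat u,\hat X)$ of \eqref{vi} with $D\hat u\in P$.

Test the equation of $u_l$ with $\varphi_l=[u_l-\hat u]_\kappa$. The
term containing $Y_l$ is non-negative, so
\[
\int_{\{\varphi_l\neq0\}}\langle X_l-\hat X,Du_l-D\hat u\rangle
\leq-\int\langle\hat X,D\varphi_l\rangle
\longrightarrow-\int\langle\hat X,D[u-\hat u]_\kappa\rangle\leq0 .
\]
The left hand side is asymptotically non-negative, so the limit is zero.
Use \eqref{para} and let $\kappa\to0$. We find $\hat X\in\B(Du)$ and
$\int\langle\hat X,D(u-\hat u)\rangle=0$. Hence $(u,\hat X)$ satisfies
\eqref{vi}.
\end{proof}

\section{Cells and their recovery}
Let $C_0:=32|B_4|$. An {\em $R$-cell} for $a\in\A$ is a solution in
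$B_R$ such that
\begin{equation}\label{cell}
\int_{B_R}|Du-DQ|^2\leq C_0 .
\end{equation}
By subharmonicity, $|Du|\leq Cs$ in $B_s$ for $1\leq s\leq R/2$.

A regular field $a_0$ has a {\em socket} $(\xi_0,T,c,\beta)$ if
\[
a_0(\xi_0+cT^{-\top}\zeta)=a_0(\xi_0)+\beta T\zeta
\qquad\text{for }|\zeta|\leq2 .
\]
For $a\in\A$ we let $a_0[a]$ be the regular field obtained by replacing
$T\zeta$ with $Ta(\zeta)$ in this formula. A solution $u$ {\em has an
$R$-cell at} $(z_0,\ell)$ if
$(c\ell)^{-1}(u(z_0+\ell Tz)-\ell\langle\xi_0,Tz\rangle)$ is an $R$-cell
for $a$. The domain of this cell is $z_0+\ell TB_R$.

\begin{lemma}[Blow-up at a critical point]\label{blow}
Let $u_l$ be solutions for regular fields $a_l$ that equal the identity
on $\{\lambda_l\leq|\xi|\leq\delta_0\}$, where $\lambda_l\to0$. Assume
$u_l\to u$ uniformly near $z_0$, where $u$ is harmonic, $Du(z_0)=0$, and
$M=D^2u(z_0)$ is invertible. Let $\bar a_l\in\A$ equal
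$a_l(\lambda_l\,\cdot)/\lambda_l$ on $B_1$. Then there are $z_l\to z_0$
such that, for every $R$, the functions
$v_l(z)=\lambda_l^{-2}u_l(z_l+\lambda_lz)$ are eventually solutions for
$\bar a_l$ in $B_R$, and
\[
\limsup_l\int_{B_R}|Dv_l-Mz|^2\leq\frac{C_0}{2|\det M|}.
\]
\end{lemma}
\begin{proof}
Let $B$ be a small ball centered at $z_0$. By Lemma \ref{savin} and the
maximum principle, eventually $|Du_l|<\delta_0$ in $B$, and the set
$E:=B\cap\{|Du_l|<\lambda_l\}$ lies in $B/2$. Let $h_l$ be the harmonic
replacement of $u_l$ in $B$. Then
$\int_B|Du_l-Dh_l|^2\leq4\lambda_l^2|E|$. Since $h_l\to u$ smoothly in
$B/2$, Chebyshev's inequality gives
\[
|E|\leq|B/2\cap\{|Dh_l|<4\lambda_l\}|+\tfrac49|E|
\leq\frac{2|B_4|\lambda_l^n}{|\det M|}+\tfrac49|E| .
\]
Take for $z_l$ the critical point of $h_l$ near $z_0$, and rescale.
\end{proof}

If also $\bar a_l\to a\in\A$ uniformly, then $v_l$ converges, up to
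constants, to an entire solution $v$ for $a$ with
$Dv-Mz\in L^2(\R^n)$. Such a solution is unique up to constants, by
monotonicity. We call it {\em the solution asymptotic to} $Q_M$.

\begin{lemma}[Contraction]\label{contr}
There is $a\in\A$, equal to the identity near $0$, with the following
property. For traceless symmetric $M$ in a conical neighborhood of
$M_0$, the solution asymptotic to $Q_M$ has a critical point at $0$,
with Hessian $\mathcal T(M)$ in the same neighborhood. Up to positive
factors, the iterates $\mathcal T^m(M)$ converge uniformly to one matrix
$M_*$.
\end{lemma}
\begin{proof}
Let $0\leq\phi\in C_c^\infty(1/2,1)$, $\phi\not\equiv0$, and set
\[
a(\xi):=\xi-\ep\phi(|\xi|)b(\xi),\qquad
b(\xi):=\frac{\langle M_0\xi,\xi\rangle}{|\xi|^2}M_0\xi .
\]
Apply the implicit function theorem to the unknown $\triangle\psi$, in
the space of H\"older continuous functions supported in $\overline B_2$.
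It gives the solution $Q_M+\psi$, which is even and depends smoothly on
$(M,\ep)$.

Put $Y(z):=b(Mz)$. Up to a negative factor, the Hessian of the
fundamental solution is $\mathcal K=(z\otimes z-|z|^2I/n)|z|^{-n-2}$.
Hence
\[
D^2\psi(0)=c\,\ep\int\phi(|Mz|)\,(Y\cdot D)\mathcal K\,dz+O(\ep^2).
\]
In polar coordinates the radial integral equals $\int\phi(s)\,ds/s$ on
every ray. Moreover $\dv(Y\mathcal K)$ has zero mean on spheres, because
$Y\mathcal K$ is homogeneous of degree $1-n$. Therefore, in the $C^1$
sense,
\[
\mathcal T(M)=M-c\,\ep\,\mathcal V(M)+O(\ep^2),
\]
where $\mathcal V(M)$ is the matrix of the second spherical harmonic of
$\dv Y$.

Let $M=M_0+N$ with $\operatorname{tr}N=\operatorname{tr}M_0N=0$. On the
unit sphere, to first order in $N$,
\[
\dv Y=n\langle M_0z,z\rangle+(2n+2)\big(\langle Nz,z\rangle
-\langle M_0z,z\rangle\langle M_0Nz,z\rangle\big).
\]
The last product vanishes if $N$ anticommutes with $M_0$. If $N$
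commutes with $M_0$, its second harmonic is $4\langle Nz,z\rangle/(n+4)$.
On these two subspaces $\mathcal V(M_0+N)=nM_0+\kappa N+O(|N|^2)$, with
$\kappa=2n+2$ and $\kappa=(2n+2)n/(n+4)$ respectively. Both numbers
exceed $n$. The map $\mathcal T$ is homogeneous of degree one by
dilation invariance. For small $\ep$ it therefore induces a contraction
on a small ball of rays around $M_0$.
\end{proof}

\begin{lemma}[Change of frame]\label{conn}
For every invertible $T$ there is $a\in\A$, equal to $TT^\top\xi$ near
$0$, for which the solution asymptotic to $Q_{M_*}$ equals $Q(T^{-1}z)$
near $0$.
\end{lemma}
\begin{proof}
Consider the pairs of symmetric matrices $(A,M)$ with $A>0$, $A:M=0$,
and $M$ of the signature of $M_0$. They form a path connected set. Given
two nearby pairs, interpolate between the two linear fields, and between
the two quadratic forms, by means of cut-off functions. The resulting
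divergence is small, is supported in an annulus, and has zero mean.
Remove it by a correction. Nesting rescaled copies of finitely many such
steps, we pass from $(I,M_*)$ to $(TT^\top,T^{-\top}M_0T^{-1})$.
\end{proof}

\begin{prop}[Recovery]\label{recv}
There is $\eta_0=\eta_0(n)>0$ with the following property. Given
$R\geq2$, an invertible $T$ and $\lambda_1\in(0,\varrho)$, there are a
constant $C$ and a regular field $a_c$, equal to the identity outside
$B_{\lambda_1}$, with a socket $(0,T,c,\beta)$, such that the following
holds for every $a\in\A$. Let $u$ be a solution in $B_1$ for a regular
field that, on $B_{4\varrho}$, is a positive multiple of $a_c[a]$ plus a
constant. If $|u-Q|\leq\eta_0$, then $u$ has an $R$-cell at some
$(z_0,\ell)$ with $1/C\leq\ell\leq C$.
\end{prop}
\begin{proof}
Nest $m$ copies of the field of Lemma \ref{contr}, then the field of
Lemma \ref{conn}, then the socket. We claim that this works if $m$ is
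large, and if the first scale and all ratios of consecutive scales are
then small. Otherwise take a sequence of counterexamples along which the
first scale and these ratios tend to zero.

For small $\eta_0$, Lemma \ref{savin} and the maximum principle give
$|Du|<3\varrho$ in $B_{2\varrho}$. So a subsequence converges there to a
harmonic function close to $Q$. It has a critical point whose Hessian
lies in the neighborhood of Lemma \ref{contr}. After $m$ applications of
Lemma \ref{blow} the Hessian is close to a multiple of $M_*$. After one
more it is close to a multiple of $T^{-\top}M_0T^{-1}$, since solutions
asymptotic to $Q_M$ depend continuously on $M$, by compactness and
uniqueness. The closeness improves as $m\to\infty$, and the multiples
are bounded above and below in terms of $m$. A last application of Lemma
\ref{blow}, in the frame $T$, followed by a dilation, gives
\eqref{cell}. This is a contradiction.
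\end{proof}

\section{Reduction to planar problems}
Let $\mathcal D:=(-1,1)^2$. We fix
\begin{equation}\label{gdef}
g(y):=\big(\mu(r)t,\ r,\ g_3(r),\dots,g_j(r)\big),\qquad
\mu(r):=1-\ep_0r^2 .
\end{equation}
Here $\ep_0>0$ is small, and $g_i\in C_c^\infty(-1,1)$ are small in
$C^5$ in terms of $\ep_0$. The set
\[
P_x:=\{\xi_x:\ |\xi_2|\leq1,\quad
|\xi_1|+|\xi_i-g_i(\xi_2)|\leq\mu(\xi_2)\ \text{ for }3\leq i\leq j\}
\]
is then convex. Let $V(y)=V_0(r)+tV_1(r)$ be smooth, and put
$G_x(y):=V(y)+\langle x,g(y)\rangle$.

Given a planar graph $\B$ and $\kappa>0$, we call a Lipschitz function
$w(x,y)$, $|x|\leq1$, a {\em $\kappa$-family} if the following hold.
\begin{itemize}
\item[(F1)] $w(x,\cdot)$ is defined on a rectangle $\mathcal D_x$ with
$(1-\kappa)\mathcal D\subset\mathcal D_x\subset\mathcal D$, and
$D_xw\in P_x$.
\item[(F2)] $|w(x,\cdot)-G_x|\leq\kappa$ on $\partial\mathcal D_x$.
\item[(F3)] For a.e.\ $x$, the function $u=w(x,\cdot)$ satisfies
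\eqref{vi} in $\mathcal D_x$, with some $X\in\B(Du)$ and some Lipschitz
obstacles $u^-\leq u\leq u^+$ that coincide on $\partial\mathcal D_x$
and satisfy
\[
\pm(u^\pm-G_x)\geq\kappa^{-1}\dist(y,\partial\mathcal D)^2-\kappa .
\]
\end{itemize}

\begin{prop}\label{slices}
Given $V$ and $\kappa$, there are $\ep_1\in(0,\kappa)$, a convex body
$P$, smooth monotone fields $A_0,A_1$ vanishing on $P$, a cut-off
function $\chi$ equal to $1$ on $P$, and radii $\Lambda_0,R_0$, with the
following properties.

Let $\B$ be any paramonotone planar graph. Let $W_l$ be smooth fields
with positive definite derivative, approaching the graph
$(0,\B(\xi_y/\ep_1))$ locally uniformly, and let $\sigma_l\searrow0$.
Then the fields
\begin{equation}\label{al}
A_0+\sigma_l\chi\,(A_1+\sigma_lW_l)
\end{equation}
are eventually regular, and equal the identity outside $B_{\Lambda_0}$.
Let $u_l$ be solutions for them in $B_{R_0}$, with
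$\int_{B_{R_0}}|Du_l-DQ|^2\leq C_0\Lambda_0^{n+2}$. Then, up to a
subsequence and additive constants, $u_l(\ep_1x,y)/\ep_1$ converges
uniformly to a $\kappa$-family.

Moreover, if $\mathcal C$ is a compact subset of the interior of $P_x$
and $\kappa$ is small, then $\mathcal C\times B_{\sqrt{\ep_1}}\subset P$.
\end{prop}

It is essential that $\ep_1$, $\Lambda_0$ and $R_0$ do not depend on
$\B$.

\begin{proof}
{\em Step 1: The field $A_1$.} Write $\check z:=(x_1,t,x_3,\dots,x_j)$.
Let $D'$ be the gradient in $(\check z,x_2)$, with dual variable $\xi'$.
Extend $V_0,V_1$ with support in $(-2,2)$, and set
\[
U^0:=\mu(r)(Q-x_2r)+x_2r+\sum_{i\geq3}g_i(r)x_i+\ep_1V(y).
\]
Let $\mathsf m$ be a smooth concave function equal to $\mu(r)(1-r^2)$ on
$[-2,2]$. For small $\ep_1$, the following finitely many functions
$H(\xi')$ are convex:
\[
\pm\xi_1\pm(\xi_i-g_i(\xi_2))-\mu(\xi_2),\qquad
\pm(\xi_t-\ep_1V_1(\xi_2))-\mathsf m(\xi_2).
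\]
Let $P'$ be the convex body where all of them are non-positive. For
$|r|\leq1$ their values at $D'U^0$ are
\begin{equation}\label{Hval}
\mu(r)(\pm t\pm x_{i'}-1),\qquad\mu(r)(\pm x_1+r^2-1).
\end{equation}
Accordingly we define
\[
\mathsf d(z):=\min\{1-|t|-\max_{i\geq3}|x_i|,\ 1-r^2-|x_1|\},\qquad
K:=\{\mathsf d>0\}.
\]
The set $K$ is a convex cylinder in the direction $x_2$.

Let $\mathsf b$ be smooth, with $\mathsf b=0$ on $(-\infty,0]$ and
$\mathsf b''>0$ on $(0,\infty)$. Let $S'$ be the field of Lemma
\ref{cut} in the variables $\xi'$, with groups chosen so that $Q$ is
bilinear. Rescale it so that it vanishes near $P'$ and is the identity
outside $B_{R_1}$, where $R_1=R_1(n)$. The field
$S'+\sum_HD(\mathsf b\circ H)$ vanishes exactly on $P'$. Its derivative
is everywhere orthogonal to $D'^2Q$, since no $H$ involves two variables
that are paired in $Q$. So both $Q$ and $U^0$ are solutions for it, for
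each fixed $r$.

Put $U:=Q+\chi_0(\check z,r)(U^0-Q)$. Here $\chi_0$ is the product of a
cut-off in $r$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$, and
a cut-off in $\check z$, equal to $1$ on $B_{2R_1}$ and supported in
$B_{3R_1}$. The cut-off in $r$ creates no error. The other one creates a
small divergence, independent of $x_2$, which for each $r$ is supported
in an annulus of the $\check z$-space and has zero mean. The map
$(\check z,r)\mapsto D'U$ is a diffeomorphism. We can therefore perform
a correction in $\check z$, with $r$ as a parameter. We get a smooth
field $A_1'$ that vanishes exactly on $P'$, is locally cocoercive, has
positive definite derivative outside $B_{R_1}$, and satisfies
$\dv'A_1'(D'U)=0$. We let $A_1:=(A_1',0)$; it has no $r$-component.

{\em Step 2: The field $A_0$.} For large $\mathsf L$ let $P_0$ be the
box where $|\xi_r|\leq\mathsf L$ and all the other coordinates are at
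most $4R_1$ in modulus. Put $K_0:=\{DQ\in P_0\}$ and
$P:=P_0\cap(P'\times\R)$. Take the field of Lemma \ref{cut} in $\R^n$,
rescaled to vanish on $P_0$. Add a small multiple of
$\sum D(\mathsf b\circ H_0)$, where $H_0$ runs over the affine functions
defining $P_0$. The latter field also has the form $(D_IG,-D_JG)$, and
we cut off its potential $G$ in the region where the former is the
identity. The result $A_0$ is monotone, vanishes exactly on $P_0$, is
the identity outside a ball, and has $Q$ as a solution. Let $\chi=1$ on
that ball, with support in $B_{\Lambda_0}$. The fields \eqref{al} are
then regular for large $l$.

{\em Step 3: Boundary values on $K_0$.} By subharmonicity the $u_l$ are
locally equi-Lipschitz. By Minty's lemma a subsequence converges to a
solution $u$ for $A_0$. We claim that, after adding a constant,
\begin{equation}\label{onK0}
\sup_{\partial K_0}|u-Q|\to0\qquad\text{as }R_0\to\infty,
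\end{equation}
uniformly with respect to all choices. Indeed, a limit of such functions
is an entire solution with $Du-DQ\in L^2$. Testing with $u-Q$ gives
$\E=0$. Thus $u=Q$ outside a ball, up to a constant. Also
$\partial_iu=\partial_iQ$ wherever $\partial_iQ$ violates the $i$-th
constraint of $P_0$. Since $\partial_iQ$ is constant in the $i$-th
direction, $u=Q$ outside $K_0$.

Let $w_\pm:=Q\pm c\dist(\cdot,\partial K_0)^2$, with $c$ so small that
$Dw_\pm$ is interior to $P_0$ inside $K_0$. Monotonicity gives
\begin{equation}\label{strict}
\langle A_0(\xi),\xi-\zeta\rangle\geq
\dist(\zeta,\partial P_0)|A_0(\xi)|\qquad\text{for }\zeta\in P_0 .
\end{equation}
Test in $K_0$ with $[u-w_\pm]_s$, where $s$ exceeds the supremum in
\eqref{onK0}. We find $Du\in P_0$ wherever $w_+-w_->2s$. So
$Du\in P_0$ on a slightly smaller box $K_0'$, and
$|u-Q|\leq\kappa_0$ on $\partial K_0'$. Here $\kappa_0\to0$ and
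$K_0'\to K_0$ as $R_0\to\infty$.

By Lemma \ref{hier}, $u$ solves the obstacle problem for $(A_1,P_0)$ in
$K_0'$. In applying the lemma we put the terms containing $1-\chi$ into
$Y_l$, where they are dominated by $\sigma_l^{-1}A_0$.

{\em Step 4: Boundary values on $K$.} We claim that, for every
$\Lambda_2$,
\begin{equation}\label{onK}
\sup_{\partial K\cap\{|x_2|\leq\Lambda_2\}}|u-U|\to0
\qquad\text{as }\mathsf L\to\infty,\ \kappa_0\to0 .
\end{equation}
After cutting off $U-Q$ for $|x_2|\geq\mathsf L/2$, the function $U$ has
gradient in $P_0$ and equals $Q$ on $\partial K_0'$. So we may test
\eqref{vi} with $\psi(r)\phi(x_2/\mathsf L)^2[u-U]_{\kappa_0}$, where
$0\leq\psi\leq1$ and $\phi$ is a cut-off supported in $(-1/2,1/2)$. Now
$|u-U|+|D'u|\leq C$ independently of $\mathsf L$, and $A_1$ has no
$r$-component. Cocoercivity therefore yields, for a.e.\ $r$,
\[
\int_{\{|u-U|>\kappa_0\}}
\langle A_1'(D'u)-A_1'(D'U),D'u-D'U\rangle\,\phi^2\,d\check z\,dx_2
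\leq C/\mathsf L .
\]
Take any sequence of such slices with $|r|\leq1$, and a locally uniform
limit $u_\infty$. By \eqref{para}, $A_1'(D'u_\infty)=A_1'(D'U)$. Strict
monotonicity and the boundary values give $u_\infty=U$ for
$|\check z|\geq3R_1/2$. At the remaining points $\E$ vanishes for each
term $D(\mathsf b\circ H)$. So $u_\infty-U$ has zero derivative in the
direction $DH(D'U)$ wherever $H(D'U)>0$. This direction depends only on
$r$, has a non-zero $\check z$-component, and leaves the value
\eqref{Hval} unchanged. Thus $u_\infty=U$ outside $K$, and \eqref{onK}
follows.

{\em Step 5: The constraint $P$.} Let now
$w_\pm:=U\pm c\,\mathsf d^2$. For small $c$, independent of $\ep_1$, the
ball $B(Dw_\pm,c\,\mathsf d)$ lies in $P$ on
$K\cap\{|x_2|\leq\mathsf L/2\}$. Let $\omega:=\exp(-c_1(|x_2|-1)_+)$.

Fix $\kappa_1>0$ and consider $\varphi=[\omega(u-w_\pm)]_{\kappa_1}$ on
$K$. It vanishes for $|x_2|\geq\Lambda_2(\kappa_1)$. By \eqref{onK} we
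may assume $\kappa_0\leq\kappa_1$, and $|u-U|\leq C\mathsf d+\kappa_1/2$
on the rest of $K$. So $\varphi$, extended by zero, is admissible in
\eqref{vi}, and $|u-w_\pm|\leq C\mathsf d$ on $\{\varphi\neq0\}$. The
analogue of \eqref{strict} for $A_1$ gives
\[
\int_{\{\varphi\neq0\}}(c-Cc_1)\,\omega\,\mathsf d\,|A_1(Du)|\leq0 .
\]
We fix $c_1$ small. Then $Du\in P$ wherever
$c\,\omega\mathsf d^2>\kappa_1$. For small $\kappa_1$ this includes any
prescribed convex set
$K_1=\{\mathsf d>d_1,\ |x_2|<\Lambda_1\}$. By Lemma \ref{hier}, $u$
solves in $K_1$ the obstacle problem for $P$ and the graph
$(0,\B(\xi_y/\ep_1))$.

On $K_1$ we have $|u-w_\pm|\leq C\mathsf d$. Hence the functions
$u+\omega(w_\pm-u)$ have gradient in $P$, by convexity. On
$\partial K_1$ they differ from $u$ by at most
$\eta:=C(d_1+e^{-c_1\Lambda_1})$. Consequently
\[
\pm(u^\pm-U)\geq c\,\mathsf d^2-\eta\qquad\text{for }|x_2|\leq1,
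\]
and $|u-U|\leq\eta$ on the corresponding part of $\partial K_1$.

{\em Step 6: Conclusion.} We have
$U(\ep_1x,y)/\ep_1=G_x(y)+O(\ep_1)$. The flux has no $x$-component, so
\eqref{vi} holds on almost every slice $\{x=\text{const}\}$. Choose
$\ep_1$ small, and then $d_1,\Lambda_1$ so that $\eta\leq\ep_1^2$. Then
choose $\kappa_1$, $\mathsf L$ and $R_0$, in this order. Properties
(F1)--(F3) follow. The last assertion is clear from the definition of
$P'$.
\end{proof}

\section{The planar problems}
Divide the range $(-1,1)$ of $r$ into equal consecutive intervals
$I_{-2},\dots,I_{j+2}$, of length $2/\alpha$, where $\alpha:=j+5$. Let
$r_i$ be the common endpoint of $I_{i-1}$ and $I_i$. In the range of $t$
we consider the intervals
\[
J_l:=[2l\varsigma,(2l+1)\varsigma],\qquad1\leq l\leq j,
\]
where $\varsigma=\varsigma(n)$ is small.

\subsection{A linear network}
Let $\mathcal H$ be the space of tuples $(\psi_0,\dots,\psi_j)$ in
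$W^{1,2}(-1,1)$ such that $\psi_{l-1}=\psi_l$ on $J_l$. Given boundary
values $\mathsf g=(\mathsf g_i^\pm)$ and $s\in\R^j$, there is a unique
$\psi\in\mathcal H$ with $\psi_i(\pm1)=\mathsf g_i^\pm$ and
\begin{equation}\label{net}
\sum_{i=0}^j\int_{-1}^1\psi_i'\phi_i'\,dt
=2\sum_{l=1}^js_l\int_{J_l}\phi_l'\,dt
\end{equation}
for all $\phi\in\mathcal H$ vanishing at $\pm1$. It is piecewise affine.
Write
\[
\psi_0(-1/2)=L_0(\mathsf g)+\sum_lc_ls_l,
\]
and let $L_l(\mathsf g)$ be the slope of $\psi_l$ on $J_l$ when $s=0$.
For $h\in\R^j$, let $\mathsf g_i^\pm(h)$ be the mean of
$\langle h,g(\pm1,\cdot)\rangle$ over $I_i$.

\begin{lemma}\label{network}
For small $\varsigma$, the map $g$ in \eqref{gdef} can be chosen so that
all $c_l\neq0$, the linear forms $\mathsf B_lh:=L_l(\mathsf g(h))$,
$1\leq l\leq j$, are independent, and
$L_0(\mathsf g(h))=\langle\xi^0,h\rangle$ with $\xi^0$ interior to
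$P_x$.
\end{lemma}
\begin{proof}
Equation \eqref{net} is Kirchhoff's law for a path of short edges, which
include the $J_l$, joined to the boundary by $2j+2$ edges of length
close to $1$. On the left of $J_l$ there are $2l$ long edges. They lead
to $\mathsf g_0^-,\dots,\mathsf g_l^-$ and to
$\mathsf g_0^+,\dots,\mathsf g_{l-2}^+$.

Let $\varsigma\to0$. The source $s_l$ produces a jump $\varsigma s_l$
across $J_l$, so $c_l/\varsigma\to-(j+1-l)/(2j+2)\neq0$. For $s=0$ the
potential on the path tends to the mean $\bar{\mathsf g}$ of the data.
Thus, for symmetric data $\mathsf g_i^\pm=\mathsf g_i$,
\[
2L_l\to-(\Sigma_l+\Sigma_{l-2}),\qquad
\Sigma_l:=\sum_{i\leq l}(\mathsf g_i-\bar{\mathsf g}),\qquad
\Sigma_{-1}=\Sigma_j=0 .
\]
Since $j$ is even, all these limits vanish only for constant data. So
symmetric data are mapped onto $\R^j$.

The data $\mathsf g_i^\pm=\pm1$ give $L_l=1$ for all $l$. The data
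$\mathsf g_i=i$ give $\Sigma_l=(l+1)(l-j)/2$, hence a non-constant
vector. So the first two components of $g$ give independent vectors when
$\ep_0$ is small. We complete them to a basis by choosing
$g_3,\dots,g_j$, which we may multiply by arbitrarily small factors.

Finally, by the maximum principle $\xi^0$ is an average of points
$g(\pm1,r)$ with $|r|<1$, and both signs have positive weight. Each
convex function $\pm\xi_1\pm(\xi_i-g_i(\xi_2))-\mu(\xi_2)$ is
non-positive at all these points, and negative for one of the two signs.
\end{proof}

We fix such $\varsigma$ and $g$. We also fix $E$ so that the image of
$[-E+1,E-1]^j$ under $(\mathsf B_l)_l$ contains $[-\pi,\pi]^j$.

\subsection{Trajectories}
Define $U_0,\dots,U_j\in C^{1,1}[-1,1]$ by
\[
U_0=0\ \text{on }J_1,\qquad U_l=U_{l-1}\ \text{on }J_l,\qquad
U_i''=\begin{cases}0&\text{on }J_i\cup J_{i+1},\\
(-1)^i\alpha&\text{elsewhere},\end{cases}
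\]
where $J_0=J_{j+1}=\emptyset$. Also let $U_{-1}=U_{j+1}=-1$ and
$U_{-2}=U_{j+2}=-2$. For $1\leq l\leq j$ the function
$(-1)^l(U_l-U_{l-1})$ is convex, and positive outside $J_l$. For small
$\varsigma$, and $0\leq i\leq j$, the function $U_i$ is $C^1$-close to
$(-1)^i\alpha t^2/2$. Let $b_l$ be the slope of $U_l$ on $J_l$, and let
$b_0:=U_0'(-1/2)$. Then $b_1,\dots,b_j$ are close to $0$, while $b_0$ is
close to $-\alpha/2$.

\subsection{The graph}
Let $\delta,\omega$ be small and $k$ large. Let $0\leq\chi\leq1$ be a
cut-off equal to $1$ near $b_1,\dots,b_j$, and supported within distance
$\omega$ of these points. Let $\vartheta\geq0$ be smooth, small in
$C^2$, supported in $(b_0-\omega,b_0+\omega)$, and equal to a constant
$\vartheta_0>0$ near $b_0$. Set
\[
f(s):=s+\frac\delta k\chi(s)\sin(ks),\qquad
\Gamma(X):=\big(f(X_t)-(\vartheta\vartheta')(X_t)X_r^2,\
\vartheta(X_t)^2X_r\big).
\]
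We start from the graph consisting of the pairs $(\xi,X)$ with
\begin{equation}\label{graph}
\xi=\Gamma(X)+(0,m),\qquad|X_r|\leq1,\qquad mX_r=|m| .
\end{equation}
For $X_t\notin\supp\vartheta$ this says that $\xi_t=f(X_t)$ and
$X_r\in\operatorname{sign}\xi_r$. The symmetric part of $\partial\Gamma$
is at least $\operatorname{diag}(1/2,\vartheta^2)$, so \eqref{graph} is
maximal monotone.

Near $(b_0,0)$ the graph is linear. Let $O$ be a rotation with
$q(\bar y)=((O\bar y)_1^2-(O\bar y)_2^2)/2$, and let $\lambda_0$ be
small. In the variables
\[
\bar\xi:=\frac{O^\top(\xi_t-b_0,\ \xi_r/\vartheta_0)}{\alpha\lambda_0},
\qquad
\bar X:=\frac{O^\top(X_t-b_0,\ \vartheta_0X_r)}{\alpha\lambda_0}
\]
the graph is the identity on $\{|\bar\xi|\leq2\}$. Around a point
$(t_c,r_c)$, this corresponds to the change of variables
\[
(t-t_c,\vartheta_0(r-r_c))=\lambda_0O\bar y,\qquad
u=b_0t+\alpha\lambda_0^2\bar u .
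\]

We now modify the graph in $\Z_1:=\{|\bar\xi|\leq1\}$. Let $\perp$
denote rotation by a right angle, and let $Dq^*=(Dq)^\perp$. Let $S^*$
be the rotated copy of $S$ that satisfies \eqref{exact} for $D^2q^*$.
For small $\epsilon>0$ define $F(\bar\xi)=Y$ by
\[
\bar\xi^\perp=(1-\epsilon)\varrho\,S^*(Y^\perp/\varrho)+\epsilon Y^\perp .
\]
Then $F$ is the identity outside $B_\varrho$, and
$F(\bar\xi)=\bar\xi/\epsilon$ for $|\bar\xi|\leq4\epsilon\varrho^2$. On
$\Z_0:=\{|\bar\xi|\leq\epsilon\varrho^2\}$ we replace $F$ by
$\varrho^2S(\bar\xi/(\epsilon\varrho^2))$. Finally we set
\begin{equation}\label{inner}
\bar X=(1-\epsilon)S(\bar\xi)+\epsilon F(\bar\xi),\qquad m:=0
\qquad\text{on }\Z_1 .
\end{equation}
This defines the graph $\B$. The field \eqref{inner} is smooth, is
cocoercive uniformly in $\epsilon$, and has positive definite derivative
outside $\Z_0$. By \eqref{exact} it has an exact solution $\mathcal W$,
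given by
\[
(D\mathcal W)^\perp=(1-\epsilon)\varrho\,S^*(Dq^*/\varrho)+\epsilon Dq^* .
\]
Up to constants, $\mathcal W=q$ outside $B_\varrho$ and
$\mathcal W=\epsilon q$ in $B_{4\varrho^2}$.

Given $\epsilon_0>0$, we tie $\epsilon$ to $k$ by
\[
k\,\epsilon\,\alpha\lambda_0^2\varrho^4=\epsilon_0 .
\]
Let $\Theta(\xi)$ be a cut-off equal to $1$ near $\Z_1$ and supported in
$\{|\bar\xi|<3/2\}$. The following facts are checked locally, from
\eqref{graph} and \eqref{inner}. The graph $\B$ is paramonotone. The
functions $X_t$ and $\vartheta(X_t)X_r$ are controlled, so that
\begin{equation}\label{ctrl}
|X_t-X_t'|+\vartheta(X_t)|X_r-X_r'|+|\Gamma(X)-\Gamma(X')|\leq C\sqrt\E
\end{equation}
with an absolute constant $C$. For small $\lambda_0$,
\begin{equation}\label{near}
|\xi-(f(X_t),m)|\leq\vartheta(X_t),\qquad
m=[(1-\Theta)\xi_r]_{\vartheta(X_t)^2}.
\end{equation}
Finally, $\Theta$ and $(1-\Theta)\xi_t$ are controlled, uniformly in
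$k$.

\subsection{The model solution}
On the strip $\{r\in I_i\}$ let $X_t^*:=U_i'(t)$. Let $X_r^*$ be
continuous in $r$, equal to $1$ at $r=-1$, and such that $\dv X^*=0$.
Then $|X_r^*|\leq1$, and
\begin{equation}\label{signs}
X_r^*(t,r_l)=\operatorname{sign}(U_l-U_{l-1})\ \ (t\notin J_l),\qquad
X_r^*=(-1)^{l-1}\ \text{on }J_l\times[r_{l-1},r_{l+1}].
\end{equation}
Here $J_l$ is understood to be empty unless $1\leq l\leq j$. On the
$i$-th strip put
\[
u_*:=U_i(t)-\frac{(-1)^i}{2\alpha}\vartheta(U_i'(t))^2(X_r^*)^2 .
\]
Differentiating, we find $Du_*=\Gamma(X^*)+O(1/k)$ inside each strip.

For $0\leq i\leq j$ the $i$-th strip contains exactly one point where
$X^*=(b_0,0)$, and there $|t|$ is close to $1/2$. Around it
$\bar u_*=\pm q$, up to a constant. On the set $\{|\bar y|<2\}$, which
we call a {\em disc}, we replace $\bar u_*$ by
$\pm\mathcal W(\pm\bar y)$, and $X^*$ by its flux. We obtain
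$X^*\in\B(\xi^*)$, with $\dv X^*=0$ and $\xi^*=Du_*+O(1/k)$ inside each
strip.

Let $\rho$ be small, and let $\theta$ be smooth and non-decreasing, with
$\theta=0$ below $1/3$ and $\theta=1$ above $2/3$. Denote by
$\Delta_l(t)$ the jump of $u_*$ across $r=r_l$. It has the sign of
$U_l-U_{l-1}$. Set
\[
v:=u_*+\sum_l\Delta_l(t)\big(\theta((r-r_l)/\rho^2)-1_{\{r>r_l\}}\big).
\]
Let $V$ be the function, affine in $t$, that equals $v$ at $t=\pm1$. It
is smooth and independent of $k$, and $V=v$ on $\partial\mathcal D$.

In the disc of the strip $i=0$, where $t_c=-1/2$, we write
$\hat y:=\bar y/\varrho^2$.

\begin{prop}[Oscillation]\label{switch}
There are $C_1,C_2$, depending only on $n$, with the following property.
Given a small $\delta$ and $\epsilon_0>0$, one can choose
$\omega,\vartheta,\lambda_0,\rho,\kappa$ and $c>0$ so that, for all
large $k$ and every $\kappa$-family $w$, there are at least $ck^j$
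disjoint cubes $x_0+k^{-1}[-E,E]^j$ with the following property. For
some constants $\mathsf c,\theta_1,\dots,\theta_j$, depending on the
cube, the function
\[
k\big(w(x_0+h/k,y)-b_0t\big)-\mathsf c-\langle\xi^0,h\rangle
-\delta\sum_lc_l\sin(\theta_l+\mathsf B_lh)-\epsilon_0q(\hat y)
\]
is bounded in modulus by $C_1\delta^2$ for $|\hat y|=2$, and by
$C_1\delta^2+C_2\epsilon_0$ for $|\hat y|\leq2$.
\end{prop}

\begin{proof}
We write $o(1)$ for a quantity that can be made arbitrarily small by
choosing $\omega,\vartheta,\lambda_0,\rho,\kappa,1/k$ small, in this
order, uniformly in $w$. Constants $C$ depend only on $n$. Constants
$C_*$ may also depend on $\omega,\vartheta,\lambda_0$. Put
$\tau:=\rho^{5/4}$ and $\mathcal I:=\{|r|<1-1/\alpha\}$. In Steps 1--3,
$u=w(x,\cdot)$ is a slice as in (F3), with $x\in[-\rho,\rho]^j$ and
$\xi=Du$.

{\em Step 1: Closeness to the model.} Let $\chi_1(t)$ be a cut-off with
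$\chi_1(\pm1)=1$, supported in $\{1-|t|<\sqrt\rho\}$, and with
$|\chi_1'|\leq C/\sqrt\rho$. Put
\begin{gather*}
g^\flat:=g(t,-1)+\big(g(t,1)-g(t,-1)\big)\theta((r-r_{-1})/\rho^2),\\
v_x:=v+\langle x,\chi_1g+(1-\chi_1)g^\flat\rangle .
\end{gather*}
Then $v_x=G_x$ on $\partial\mathcal D$, $|\partial_tv_x|\leq C$, and
\begin{equation}\label{vx}
\int|\partial_tv_x-\xi_t^*|^2
+\int\big((X_r-X_r^*)(\partial_rv_x-\xi_r^*)\big)_+\leq C_*\rho^{3/2}.
\end{equation}
For the second integral, note that $|X_r|\leq1$. By \eqref{signs}, the
steep part of $\partial_rv_x$ near $r_l$ has the sign of
$X_r^*(t,r_l)=\pm1$, so it contributes only $O(\rho^2)$.

Let $\mathsf z:=[u-v_x]_{\sqrt\kappa}$. Let $\phi$ be a cut-off in
$\mathcal D$ equal to $1$ near $\{|t|\leq1-\tau/4\}\times\overline{\mathcal I}$.
By (F2) and (F3), for small $\kappa$ the function
$\mathsf z+\phi^2(u-v_x-\mathsf z)$ is admissible in \eqref{vi}. Its
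gradient is
\[
\varpi D(u-v_x)+O(\sqrt\kappa)\,\phi D\phi,\qquad
\varpi:=\phi^2+(1-\phi^2)1_{\{\mathsf z\neq0\}} .
\]
Subtract the equation of $X^*$, and use \eqref{ctrl}, \eqref{vx} and
Young's inequality. We get
\begin{equation}\label{close}
\int\varpi\,\langle X-X^*,\xi-\xi^*\rangle\leq C_*\rho^{3/2}.
\end{equation}
Outside the discs $\Theta(\xi^*)=0$, so $|\xi_t-\xi_t^*|^2\leq C_*\E$
there. Hence
\begin{equation}\label{zt}
\int_{\mathcal D_x\setminus\text{discs}}
\big(\mathsf z_t^2+\phi^2|u_t-\xi_t^*|^2\big)\leq C_*\rho^{3/2}.
\end{equation}
In particular $\int\phi^2u_t^2\leq C$, using \eqref{near} on the discs.

Testing \eqref{vi} with $[u]_C$ shows that $u_t=0$ on $\{|u|>C\}$, so
$|u|\leq C$. By (F3) the obstacles are not touched on $\supp\phi$, and
$\dv X=0$ there.

We record two consequences. First, by \eqref{zt} and Fubini's theorem
there are $r_l^-<r_l<r_l^+$, at distance between $\sqrt\rho/2$ and
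$\sqrt\rho$ from $r_l$, such that
\begin{equation}\label{lines}
\sup_t|u-u_*|(t,r_l^\pm)\leq C_*\sqrt\rho .
\end{equation}
The same lines can be chosen for any two given slices. Second, for each
fixed $0\leq\psi\in C_c^1(-1,1)$,
\begin{equation}\label{avg}
\sup_{r\in\mathcal I}\Big|\int\psi(t)(X_r-X_r^*)\,dt\Big|=o(1).
\end{equation}
Indeed, the $r$-derivative of this integral is
$\int\psi'(X_t-X_t^*)\,dt$, which is small in $L^1$. The integral itself
is non-positive on $I_{-1}$, where $X_r^*=1$, and non-negative on
$I_{j+1}$, where $X_r^*=-1$.

{\em Step 2: Derivatives of controlled functions.} Let $\Delta_s$ denote
the difference with step $s$ in the variable $t$, and let
$\E_s=\langle\Delta_sX,\Delta_s\xi\rangle$. For a cut-off $\psi$
supported where $\phi=1$,
\[
\int\E_s\psi^2=-\int\Delta_su\,\Delta_sX_t\,(\psi^2)_t
-\int\Delta_su\,\Delta_sX_r\,(\psi^2)_r .
\]
The first term is estimated by \eqref{ctrl}. In the second we write
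$\Delta_su=\int_0^sf(X_t(t+s',r))\,ds'+\mathcal R$. By \eqref{ctrl} and
\eqref{near},
\[
|\mathcal R\,\Delta_sX_r|\leq Cs\sqrt{\E_s}+C\int_0^s\sqrt{\E_{s'}}\,ds' .
\]
In the remaining part we move $\Delta_s$ from the bounded function $X_r$
to the other factors, and use \eqref{ctrl} again. Take the supremum over
steps not larger than $s$, and use Young's inequality. This gives
\[
\limsup_{s\to0}s^{-2}\int\E_s\psi^2
\leq C\int(1+u_t^2)(|D\psi|^2+|\psi_{tr}|).
\]
Choose $\psi=1$ on $\{|t|\leq1-\tau\}\times\mathcal I$. Since
$\rho^{3/2}\leq\tau$, the right hand side is at most $C_*/\tau$ by
\eqref{zt}.

In particular $\partial_rX_r=-\partial_tX_t\in L^2_{\rm loc}$. The usual
difference quotient argument now works in the direction $r$ as well, and
every controlled function belongs to $W^{1,2}_{\rm loc}$ in that region.

For $F=X_t$ and $F=\Theta$, interpolation with \eqref{close} gives
\[
\int_{\mathcal I}\sup_{|t|\leq1-\tau}|F-F^*|^2\,dr
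\leq C_*\rho^{3/4}\tau^{-1/2}=C_*\rho^{1/8}.
\]
Call a line $\{r=\text{const}\}$ {\em good} if both suprema are at most
$C_*\rho^{1/16}$. The other lines have total measure at most
$2\rho^{1/16}$.

{\em Step 3: Exact flatness.} We use the identity
\[
\partial_t((1-\Theta)\xi_r)=\partial_r((1-\Theta)\xi_t)
-\Theta_t\xi_r+\Theta_r\xi_t .
\]
Together with \eqref{near} and Step 2, it shows that $m$ is continuous
in $t$ on almost every line.

We claim that, on almost every line, {\em each component of $\{m\neq0\}$
reaches one of the ends $|t|=1-\tau$.} On $\{m\neq0\}$ we have
$X_r=\pm1$, so $\partial_tX_t=-\partial_rX_r=0$ a.e.\ there. Fix an
interval with rational endpoints, and consider the set of those $r$ for
which $m\neq0$ on this interval. For almost all such $r$ the flux $X$ is
constant on the interval, and so $u(\cdot,r)$ is affine. Differentiating
at density points, $u_r(\cdot,r)$ is affine as well. Thus
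$m=u_r-\Gamma_r(X)$ is affine on each component, and cannot vanish at
both of its endpoints. The claim follows.

On such a component $X_r=\operatorname{sign}m$. We compare this with
\eqref{avg} and \eqref{signs}. For any fixed compact intervals $J'$ in
the interior of $J_l$, $I'\subset(r_{l-1},r_{l+1})$ and $I''\subset I_0$,
we obtain
\begin{gather}
m=0\quad\text{on }J'\times I'\ \text{ and on }\ \{|t|\leq9/10\}\times I'',
\label{m0}\\
(-1)^{l-1}m\geq0\quad\text{on }J'\times(r_{l-1}^-,r_{l+1}^+).
\label{msign}
\end{gather}
Indeed, a component of sign $(-1)^l$ would cover a fixed part of
$J_l\setminus J'$, where $X_r^*$ is close to $(-1)^{l-1}$. A component
of sign $(-1)^{l-1}$ starting in $J'\times I'$ would cover a fixed
interval near an end, where $X_r^*$ stays away from $(-1)^{l-1}$. The
latter argument excludes both signs on $I''$.

We need one more observation. For a.e.\ $t$, consider an open
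$r$-interval on which $m=0$ and $X_t\notin\supp\vartheta$. There
$u_r=0$. Differentiating twice in $t$ at density points, as above, we
see that
\begin{equation}\label{facet}
\text{$X_t$ is constant and $X_r$ is affine on every such interval.}
\end{equation}

Suppose that $l$ is odd; the other case is symmetric. Take a typical
$t\in J'$, so that $X(t,\cdot)$ is continuous. By \eqref{lines}, $u$
increases by a fixed amount across each of the short intervals
$(r_{l\pm1}^-,r_{l\pm1}^+)$. So each of them contains a point where
$X_r=1$. Between these two points, consider a maximal interval on which
$X_r<1$ and $X_t\notin\supp\vartheta$. By \eqref{msign}, $m=0$ on it. By
\eqref{facet}, $X_t$ is constant on it, so $X_r=1$ at both endpoints,
and $X_r$ is affine. This is impossible. Therefore $X_r=1$, and hence
$\partial_tX_t=0$, almost everywhere on
$(J'\times I')\cap\{X_t\notin\supp\vartheta\}$.

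On a good line $X_t$ is close to $b_l$. By \eqref{m0}, \eqref{facet} and
continuity, its value is then the same on all of $I'$. We conclude that
there is a number $\beta_l=\beta_l(x)$, with $\chi(\beta_l)=1$, such
that
\begin{equation}\label{flat}
X_t=\beta_l,\qquad u_t=f(\beta_l),\qquad u_r=0
\qquad\text{on }J'\times I' .
\end{equation}
Similarly, by \eqref{m0} and \eqref{facet},
\begin{equation}\label{rigid}
u(-1/2\pm2\omega,\cdot)\ \text{ is constant on }I'' .
\end{equation}
From now on $J',I',I''$ exhaust their intervals up to $o(1)$.

{\em Step 4: Derivatives in $x$ near the boundary.} By \eqref{zt},
\[
\int_{\mathcal I}|w(x,\cdot)-G_x|(1-\tau,r)\,dr
\leq C_*(\tau+\sqrt\tau\,\rho^{3/4})=o(1)\rho .
\]
So the mean of $D_xw(x,1-\tau,r)$ over $x\in[-\rho,\rho]^j$ is
$g(1,r)+o(1)$ in $L^1(\mathcal I)$. Now $g(1,r)$ is an exposed point of
$P_x$. Indeed, for $\xi_x\in P_x$ and $3\leq i\leq j$,
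\[
\mu(r)+\mu'(r)(\xi_2-r)-\xi_1\geq\ep_0(\xi_2-r)^2+|\xi_i-g_i(\xi_2)|,
\]
and the left hand side is affine and vanishes at $g(1,r)$. Hence the
mean of $|D_xw(x,1-\tau,r)-g(1,r)|$ over $x$ and $r$ is $o(1)$. The same
holds at the other end.

Divide $[-\rho,\rho]^j$ into cubes of side $4E/k$. By Chebyshev's
inequality these means are $o(1)$ on at least half of the cubes. Fix one
such cube, and a point $x_0$ near its center at which (F3) holds. For
a.e.\ $h\in[-E,E]^j$ put
\[
u:=w(x_0,\cdot),\quad u':=w(x_0+h/k,\cdot),\quad
\Psi:=k(u'-u),\quad Y:=k(X'-X).
\]
By (F1), $|\Psi|\leq C$. A Lipschitz function whose gradient is
$L^1$-close to a constant is uniformly close to an affine function.
Therefore the mean $\Psi_i(t)$ of $\Psi(t,\cdot)$ over $I_i$ satisfies
\begin{equation}\label{bdry}
\Psi_i(\pm(1-\tau))=\mathsf g_i^\pm(h)+o(1),\qquad0\leq i\leq j .
\end{equation}

{\em Step 5: The network equation.} In this step
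$\E:=\langle Y,D\Psi\rangle$, so $|Y_t|\leq C\sqrt\E$. Since
$m(X_r'-X_r)\leq0$, we get from \eqref{ctrl} and \eqref{near} the
one-sided bounds
\begin{equation}\label{onesided}
u_rY_r\leq C\sqrt\E,\qquad u'_rY_r\geq-C\sqrt\E .
\end{equation}
For $t$ outside a fixed neighborhood of $J_l$, define $\zeta_l:=0$ for
$r<r_l^-$, $\zeta_l:=1$ for $r>r_l^+$, and in between
\[
\zeta_l:=\theta\Big(\frac{u-U_{l-1}}{U_l-U_{l-1}}\Big)
\qquad\text{or}\qquad
\zeta_l:=\theta\Big(\frac{u'-U_{l-1}}{U_l-U_{l-1}}\Big).
\]
Both versions are Lipschitz, by \eqref{lines}. By \eqref{onesided}, one
of them satisfies $Y_r\partial_r\zeta_l\leq C\sqrt\E$, and the other
satisfies $Y_r\partial_r\zeta_l\geq-C\sqrt\E$. In both cases
$|\partial_t\zeta_l|\leq C\,\Xi$, where $\Xi:=1+|u_t|+|u_t'|$. For
$1\leq l\leq j$ these constants also depend on the chosen neighborhood.

Test $\dv Y=0$ with $(\Psi+C)\psi(t)^2\zeta_{-1}^2(1-\zeta_{j+2})^2$,
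where $\Psi+C\geq0$. Choose the versions for which the terms containing
$Y_r$ are bounded from below. This yields
\[
\int_{\{r_{-1}^+<r<r_{j+2}^-\}}\E\psi^2\leq C\int(\psi'^2+\psi^2\Xi^2).
\]
Let $d:=1-|t|$, and take first $\psi=(d-\tau/2)_+$ and then
$\psi=(d-\tau/2)_+/\sqrt d$. On the same band we obtain
\begin{equation}\label{energy}
\int_{\{|t|\leq9/10\}}\E\leq C,\qquad
\int_{\{d\geq\tau\}}\E\,d\leq C\log(1/\rho).
\end{equation}

Let $\phi\in\mathcal H$ be Lipschitz and vanish for $d\leq\tau$. Assume
at first that $\phi_{l-1}=\phi_l$ in a neighborhood of $J_l$. Put
$\phi_{-1}=\phi_{j+1}=0$ and test with
$\sum_{l=0}^{j+1}(\phi_l-\phi_{l-1})\zeta_l$. We choose the version of
$\zeta_l$ separately for the positive and the negative part of
$\phi_l-\phi_{l-1}$, and then make the opposite choices. With
$N:=\{d\geq\tau\}\cap\bigcup_l\{r_l^-<r<r_l^+\}$, we get
\[
\Big|\sum_{i=0}^j\int_{\{r\in I_i\}}Y_t\phi_i'\Big|
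\leq C_\phi\int_N\sqrt\E\,\Xi
\leq C_\phi\Big(\log(1/\rho)\int_N\frac{\Xi^2}d\Big)^{1/2}.
\]
By \eqref{zt}, the last integral is at most
$C_*(\sqrt\rho\log(1/\rho)+\rho^{3/2}/\tau)$. Thus
\begin{equation}\label{kirch}
\sum_{i=0}^j\int_{\{r\in I_i\}}Y_t\phi_i'=o(1).
\end{equation}
The first bound in \eqref{energy} allows us to drop the extra assumption
on $\phi$, by approximation.

Next we express $Y_t$ through $\Psi_t$. Consider a line that is good for
both slices, and stay outside the discs. There neither gradient lies in
$\Z_1$, so
\[
\Psi_t=k(\Gamma_t(X')-\Gamma_t(X)),\qquad|\Psi_t|\leq C\sqrt\E .
\]
This equals $Y_t$, except on the intervals $J_l$ that belong to the
strip and on a set of times of measure $O(\omega)$ in $\{|t|\leq9/10\}$.
On $J'\times I'$, \eqref{flat} gives $\Psi_r=0$ and
\begin{equation}\label{source}
\Psi_t=Y_t+s_l,\qquad
s_l:=\delta\big(\sin(\theta_l+\mathsf y_l)-\sin\theta_l\big).
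\end{equation}
Here $\theta_l:=k\beta_l(x_0)$, and $\mathsf y_l$ is the constant value
of $Y_t$ on $J'\times I'$.

The excluded lines are negligible. They contribute $o(1)$ to increments
of $\Psi_i$, since $\Psi$ is bounded. By \eqref{energy}, the lines that
are not good contribute at most $C\rho^{1/32}\log(1/\rho)$ to
$\int|Y_t|$. Lines meeting a disc have measure
$O(\lambda_0/\vartheta_0)$, and need to be excluded only for
$|t|\leq9/10$.

It follows that $|\Psi_i(t)-\Psi_i(t')|\leq C|t-t'|^{1/2}+o(1)$ for
$|t|,|t'|\leq9/10$, and that $\Psi_{l-1}=\Psi_l+o(1)$ on $J_l$. Apply
\eqref{kirch} to piecewise affine $\phi$, with nodes at the endpoints of
the $J_l$ and at $t=-1/2$. Together with \eqref{bdry} and
\eqref{source}, this shows that the nodal values of $(\Psi_i)$ solve the
finite linear system \eqref{net} up to $o(1)$, with data $\mathsf g(h)$
and sources $s_l$. Since $|s_l|\leq2\delta$, we first get
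$\mathsf y_l=\mathsf B_lh+O(\delta)+o(1)$. Substituting into
\eqref{source}, we obtain
\begin{equation}\label{psi0}
\Psi_0(-1/2)=\langle\xi^0,h\rangle
+\delta\sum_lc_l\big(\sin(\theta_l+\mathsf B_lh)-\sin\theta_l\big)
+O(\delta^2)+o(1).
\end{equation}

{\em Step 6: The shape of one slice in the disc.} We work in the barred
variables of the strip $i=0$. By \eqref{close}, $D\bar u-Dq$ is small in
$L^1$ on $\{5/4<|\bar y|<7/4\}$. So, after adding a constant,
$|\bar u-\mathcal W|\leq\eta=o(1)$ on some circle surrounding $B_1$.
Test with $[\bar u-\mathcal W]_\eta$. The gradient of this function
vanishes except where both $D\bar u$ and $D\mathcal W$ lie in $\Z_0$.
Thus $|\bar u-\mathcal W|\leq\eta+C\epsilon$ in $B_1$. By Lemma
\ref{savin},
\begin{equation}\label{zone2}
D\bar u=Dq+o(1)\quad\text{locally on }
\{|\bar y|>\varrho,\ Dq\in\operatorname{int}\{S=0\}\}.
\end{equation}

Let $\mathsf s$ be the stream function,
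$D\mathsf s=\bar X^\perp/\epsilon$. It solves a monotone equation with
flux $(D\bar u)^\perp$. By \eqref{zone2} we may assume
$\mathsf s=q^*+o(1)$ on $\partial B_{2\varrho}$. Now compare $\mathsf s$
with the stream function of $\mathcal W$. The comparison is exact,
because \eqref{inner} is cocoercive. So $\mathsf s=q^*+o(1)$ for
$\varrho^2\leq|\bar y|\leq2\varrho$. Lemma \ref{savin}, applied to
$\mathsf s$, gives
\begin{equation}\label{zone4}
D\bar u=\epsilon(Dq+o(1))\quad\text{locally on }
\{|\bar y|>\varrho^2,\ Dq^*/\varrho\in\operatorname{int}\{S^*=0\}\}.
\end{equation}
In the original variables this means that, for some constant
$\mathsf c(x)$,
\begin{equation}\label{shape}
k(w(x,y)-b_0t)=\mathsf c(x)+\epsilon_0q(\hat y)+o(1)
\qquad\text{for }3/2\leq|\hat y|\leq3 .
\end{equation}
Repeating the comparison with $\mathcal W$ on $\{|\hat y|\leq2\}$, we
get \eqref{shape} there with an additional error $C_2\epsilon_0$.

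We also claim that
\begin{equation}\label{spots}
|\{D\bar u\in\Z_0\}\cap\{|\hat y|>3/2\}|=o(1).
\end{equation}
On the sets in \eqref{zone2} and \eqref{zone4} this is clear. Outside
$B_1$, and where $S(Dq)\neq0$, it follows from \eqref{close}. Indeed, in
the latter region the condition $D\bar u\in\Z_0$ forces
$\E\geq\langle S(Dq),Dq\rangle-o(1)$, where $\E$ now compares $\bar u$
with $\mathcal W$. There remains, up to a null set, the part of
$B_\varrho$ where $S^*(Dq^*/\varrho)\neq0$. There the same condition
forces $|\bar X|/\epsilon\leq\varrho^2$, and hence, as in
\eqref{strict},
\[
\E/\epsilon\geq3\varrho^3|S^*(Dq^*/\varrho)|-o(1).
\]
On the other hand $\int_{B_{2\varrho}}\E/\epsilon=o(1)$, by the
divergence theorem and \eqref{zone2}. This proves \eqref{spots}.

{\em Step 7: Conclusion.} Surround the disc by a rectangle
$\mathcal R\subset\{r\in I''\}$. Its vertical sides lie on
$t=-1/2\pm2\omega$. Its horizontal sides lie on lines that are good for
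both slices and on which the first integral in \eqref{energy} is
bounded. By \eqref{rigid} and Step 5,
\[
|\Psi-\Psi_0(-1/2)|\leq\eta=o(1)\qquad\text{on }\partial\mathcal R .
\]
Test $\dv Y=0$ with $\varphi=[\Psi-\Psi_0(-1/2)]_\eta$. By \eqref{m0},
$m$ vanishes in $\mathcal R$ for both slices. So $D\varphi=0$ except
where both gradients lie in $\Z_0$, and there
$|D\varphi|\leq C_*\epsilon_0$. The measure in \eqref{spots} tends to
zero as $\rho,\kappa,1/k\to0$, for fixed $\omega,\vartheta,\lambda_0$.
By Poincar\'e's inequality on $\mathcal R\setminus\{|\hat y|\leq3/2\}$,
the mean of $|\varphi|$ over the annulus in \eqref{shape} is therefore
$o(1)$. Hence
\[
\mathsf c(x_0+h/k)-\mathsf c(x_0)=\Psi_0(-1/2)+o(1).
\]
We combine this with \eqref{psi0} and \eqref{shape}, and make all $o(1)$
terms smaller than $\delta^2$. The assertion follows for a.e.\ $h$, and
then for all $h$ by continuity.
\end{proof}

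\section{One generation of cells}
Let $\Pi$ be a cyclic permutation of the $n$ coordinates, let
$D_k(x,y):=(x/k,y)$, and put $T_k:=D_k\Pi$. Then
\begin{equation}\label{Tn}
T_k^n=k^{2-n}I .
\end{equation}

\begin{prop}\label{gen}
There are $R$, which can be taken arbitrarily large, and $C$, with the
following property. For every large $k$ and every
$0<\beta\leq\beta_0(k)$ there is $a_0\in\A$ with a socket
$(\xi_0,T_k,c_k,\beta)$ contained in $B_1$. The number $kc_k$ is
independent of $k$ and $\beta$. For every $a\in\A$, every $R$-cell for
$a_0[a]$ has at least $k^{n-2}/C$ $R$-cells. Their domains are disjoint
and contained in $B_{R/4}$, and they satisfy $1/C\leq\ell\leq C$.
\end{prop}
\begin{proof}
{\em Step 1: Parameters and coordinates.} Let $\eta_0$ be as in
Proposition \ref{recv}. Put $C_3:=C_2+1$, and take $\Lambda$ so large
that $C_3(1+4n)\Lambda^{-2}\leq\eta_0/4$. Let $\delta$ be small and
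$\epsilon_0:=\delta^{5/3}\Lambda^{-2}$. Apply Proposition \ref{switch},
and then Proposition \ref{slices} with the resulting $V$ and $\kappa$.
Put $R:=R_0/\Lambda_0$. None of these quantities depends on $k$.

In each cube of Proposition \ref{switch}, choose $h_*\in[-E+1,E-1]^j$
with $\sin(\theta_l+\mathsf B_lh_*)=-(-1)^l\operatorname{sign}c_l$ for
all $l$. Introduce the coordinates
\[
\hat x_l:=\Lambda\delta^{-1/3}|c_l|^{1/2}\mathsf B_l(h-h_*),\qquad
\hat z:=(\hat x,\hat y),
\]
and the form $\hat Q:=\frac12\sum_l(-1)^l\hat x_l^2+q(\hat y)$. This
form is orthogonally equivalent to $Q$. Let $\hat w$ be the function
$\epsilon_0^{-1}(k(w-b_0t)-\langle\xi^0,h\rangle)$, minus a suitable
constant. On $\{|\hat x|\leq\Lambda\}$ Taylor's formula gives
\begin{equation}\label{cyl}
|\hat w-\hat Q|<\eta_0/4\ \text{ for }|\hat y|=2,\qquad
|\hat w-\hat Q|<C_3\ \text{ for }|\hat y|\leq2 .
\end{equation}
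Indeed, the errors $C(\delta^2+\delta^{7/3})/\epsilon_0$ tend to zero
with $\delta$.

In terms of the original variables, this is a change \eqref{aff} with
\[
\xi_0=(\xi^0,\ep_1b_0,0),\qquad c=\ep_1\epsilon_0/k,\qquad T=D_kT_0 .
\]
The matrix $T_0$ does not depend on $k$ or on the cube. Let $O_0$ be
orthogonal with $\hat Q\circ O_0=Q$. Take $a_c$ from Proposition
\ref{recv}, with this $R$, with the matrix $(T_0O_0)^{-1}\Pi$, and with
$\lambda_1\leq\eta_0/(16\Lambda)$. We view it in the coordinates
$\hat z$ by means of $O_0$.

{\em Step 2: The field.} Let $\B_\sigma$ equal $\B$ on
$\{|\bar\xi|\leq3/2\}$, and equal the mollification of $\B$ at scale
$\sigma$ elsewhere. It is smooth and monotone, because $\B$ is affine
near $\{|\bar\xi|=3/2\}$. For $a\in\A$, let $\tilde a$ be the field that
becomes $a_c[a]$ in the coordinates $\hat z$. Consider \eqref{al} with
\[
W:=(0,\B_\sigma(\xi_y/\ep_1))+\sigma\tilde a .
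\]
As $\sigma\to0$, these fields approach the required graph uniformly with
respect to $a\in\A$. We argue by contradiction, using Propositions
\ref{slices} and \ref{switch}. For all $\sigma\leq\sigma_0(k)$, every
solution in $B_{R_0}$ that satisfies the bound in Proposition
\ref{slices} has at least $ck^j$ disjoint cylinders on which its
normalization $\hat u$ satisfies \eqref{cyl}.

{\em Step 3: Inside a cylinder.} The set
$\{|\hat\xi_x|\leq2\Lambda,\ |\hat\xi_y|\leq4\}$ corresponds to a subset
of $P$, since on it $|\xi_x-\xi^0|\leq C\delta^{4/3}$. Up to a positive
factor and an additive constant, the field there is
\[
(0,S(\hat\xi_y))+\sigma'a_c[a](\hat\xi),\qquad\sigma'>0 .
\]
Let $\hat z_-$ be the projection of $\hat z$ on the negative eigenspace
of $\hat Q$, and put
\[
\psi:=\frac{\eta_0}4+\frac{C_3}{\Lambda^2}\big(|\hat x|^2+n(4-|\hat y|^2)\big)
+2\lambda_1(2\Lambda-|\hat z_-|).
\]
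By \eqref{cyl}, $\hat u\leq\hat Q+\psi$ on the boundary of the cylinder.
Suppose that $\hat u-\hat Q-\psi$ has an interior maximum. It does not
lie on $\{\hat z_-=0\}$, since $\hat u$ is smooth. At other points
$|D(\hat Q+\psi)|\geq2\lambda_1$, so $a_c[a]$ is the identity near this
gradient. There $D^2_{\hat y}\psi\leq0$ and $\triangle\psi<0$. By
\eqref{exact}, $\hat Q+\psi$ is then a strict supersolution, which is a
contradiction.

The symmetric lower bound holds as well. Thus
$|\hat u-\hat Q|\leq\eta_0$ in $B_1$. Since $S(\hat\xi_y)=0$ on
$B_{4\varrho}$, Proposition \ref{recv} gives an $R$-cell in every
cylinder.

The socket of $a_c$ is a socket of the whole field. Its matrix is
$D_k\Pi$, and its factor $\beta$ is a constant multiple of $\sigma^3$,
so $\beta$ takes all small values. Finally we rescale gradients and
lengths by $\Lambda_0$, so that the field belongs to $\A$. The cylinders
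lie in a fixed bounded set, and hence in $B_{R/4}$ when $R_0$ is large.
\end{proof}

\section{Proofs of the theorems}
\begin{proof}[Proof of Theorem \ref{main2}]
{\em Step 1: The vector field.} Take $R$ in Proposition \ref{gen} so
large that \eqref{cell} implies
\begin{equation}\label{osc}
\inf_{\xi\in\R^n}\int_{B_{R/2}}|Du-\xi|\geq1 .
\end{equation}
Let $\Phi(\zeta):=\xi_0+c_kT_k^{-\top}\zeta$. By \eqref{Tn}, $\Phi^n$ is
a homothety with ratio
\[
\lambda:=c_k^nk^{n-2}=c\,k^{-2},
\]
and its center $\xi_\infty$ lies in $B_1$. Given $p$, define $\beta$ by
$\beta^nk^{2-n}=\lambda^{p-1}$. Once $k$ is fixed, we have
$\beta\leq\beta_0(k)$ for all large $p$. This determines $p_0$.

Let $a^{(0)}$ be the identity and $a^{(i+1)}:=a_0[a^{(i)}]$. The fields
$a^{(i)}$ and $a^{(i+1)}$ agree outside $\Phi^i(B_1)$. They converge
uniformly to a field $a^{(\infty)}$, which is smooth with positive
definite derivative outside $\xi_\infty$. The field
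$a(\xi):=a^{(\infty)}(\xi_\infty+\xi)-a^{(\infty)}(\xi_\infty)$
satisfies
\[
a(\lambda\xi)=\lambda^{p-1}a(\xi)\qquad\text{for }|\xi|\leq1 .
\]
We keep $a$ on $B_1$, and extend it to $\R^n$ by this identity. Then
\eqref{asp} holds, by compactness of the annulus
$\{\lambda\leq|\xi|\leq1\}$.

{\em Step 2: The solution.} Let $u_i$ be the solution for $a^{(i)}$ in
$B_R$ with boundary values $Q$. It satisfies \eqref{cell}, by the
estimate in the proof of Lemma \ref{blow}. Iterate Proposition
\ref{gen}, keeping exactly $N:=\lceil k^{n-2}/C\rceil$ cells each time.
By \eqref{Tn}, the domains of generation $nm$ are disjoint balls. Each
contains $N^n$ balls of generation $n(m+1)$, and the ratio of the radii
lies between $C^{-n}k^{2-n}$ and $C^nk^{2-n}$.

Along a diagonal subsequence all these balls converge, and
$u_i-\langle\xi_\infty,z\rangle$ converges in $B_{R/2}$ to a Lipschitz
function $u$. By Minty's lemma $u$ is a solution for
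$a^{(\infty)}(\xi_\infty+\cdot)$, and \eqref{cell} passes to the limit
in every cell. So, for each ball $B$ of generation $nm$ and of radius
$s$, \eqref{osc} gives
\begin{equation}\label{ball}
|Du|\leq CR\lambda^m\ \text{ in }B/2,\qquad
\int_B\int_B\frac{|Du(z)-Du(z')|}{|z-z'|^{n+\gamma}}\,dz\,dz'
\geq c\lambda^ms^{n-\gamma}.
\end{equation}
Restrict $u$ to $B/2$, for one ball $B$ whose generation is so high that
$|Du|<1$ there. Then $u$ solves \eqref{eq} for $a$, and it is of class
$C^1$ by \cite{DiB,To}. Let $\Sigma\subset B/4$ be the Cantor set
defined by the descendants of $B$. By \eqref{ball}, $Du=0$ on $\Sigma$.

{\em Step 3: Choice of $k$.} Every ball centered on $\Sigma$ contains a
ball of the construction. Sum the second estimate in \eqref{ball} over
its descendants of generation $nm$. The sum is at least a constant times
the $m$-th power of
\[
N^n\lambda\,(C^{-n}k^{2-n})^{n-\gamma}\geq c\,k^{\gamma(n-2)-2},
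\]
where $c$ does not depend on $k$. Since $\gamma(n-2)>2$, this exceeds
$1$ for large $k$. Hence $Du\notin W^{\gamma,1}$ in the given ball.

Finally, distribute mass equally among the descendants of $B$. The mass
distribution principle gives
\[
\dim_{\mathcal H}\Sigma\geq\frac{\log N^n}{\log(C^nk^{n-2})},
\]
and the right hand side tends to $n$ as $k\to\infty$. We fix $k$ large,
and dilate $B/2$ onto $B_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
For $n=6$ apply Theorem \ref{main2} with $\gamma=3/4$, and recall that
$BV\subset W^{\gamma,1}$ on balls. We may assume $p_0\geq4$.

For $n>6$, extend the solution so that it does not depend on the new
variables. For $(\xi,\xi')\in\R^6\times\R^{n-6}$ put
\[
\tilde a(\xi,\xi'):=\big(a(\xi)+|\xi'|^{p-2}\xi,\quad
\ep|\xi|^{p-2}\xi'+\Lambda|\xi'|^{p-2}\xi'\big).
\]
Then $\tilde a(\xi,0)=(a(\xi),0)$. The diagonal blocks of
$\partial\tilde a$ are bounded from below by
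\[
A:=\nu|\xi|^{p-2}+|\xi'|^{p-2},\qquad
A':=\ep|\xi|^{p-2}+\Lambda|\xi'|^{p-2}.
\]
The squared norms of the off-diagonal blocks are at most
\[
C|\xi'|^{2p-6}|\xi|^2+C\ep^2|\xi|^{2p-6}|\xi'|^2
\leq C(\Lambda^{-1}+\ep)AA' .
\]
So \eqref{asp} holds for small $\ep$ and large $\Lambda$.
\end{proof}

\section{Comparisons, open problems}\label{open}
\subsection{The flux}
In the examples $a(Du)$ belongs to $W^{1,2}_{\rm loc}$, as it must by
\cite{DKM1}. On cells of generation $nm$ the flux has size
$\lambda^{m(p-1)}$, while the gradient has size $\lambda^m$. The passage
from $Du$ to non-linear expressions of it in \cite{Uh,Min,AKM} is
therefore necessary in general, already for $\mu=0$.

\subsection{The model case}
By Theorem \ref{main1}, a proof that $p$-harmonic functions have second
derivatives for all $p$ and $n$ must use more than \eqref{asp}. Our
fields are homogeneous only under a discrete group of dilations, and the
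non-symmetry of $\partial a$ is used in Lemma \ref{cut} and in the
corrections. We do not know whether there are examples with $a=DF$.

\subsection{The range of $p$ and $n$}
The size of $p_0$ reflects the choice of $\sigma$ in Section 6, which we
have not quantified. The smallest possible exponent $p$ is not
determined here, and neither is the smallest possible dimension.

\end{document}
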